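\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{array}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title{\textbf{On the symplectic cone of sphere bundles over the projective plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{center}
\footnotesize{\textbf{Abstract}}
\end{center}
{\footnotesize For every $S^2$-bundle over $\mathbb{CP}^2$ with Pontryagin number $p\geq 0$, we determine the cohomology classes that can be reached by deforming a K\"ahler form through symplectic forms. For $p\geq 5$ they fill the open cone spanned by the hyperplane class of the base and the first Chern class. This cone is independent of $p$, although the K\"ahler cones shrink to a ray as $p$ grows. It follows that there are simply connected symplectic 6-manifolds with $c_1$ in the closure of the symplectic cone and with $c_1^3$ arbitrarily large.}

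\section{Introduction}
\noindent \textbf{1.1.} Let $(X,\Omega)$ be a closed symplectic manifold. The classes of the symplectic forms that are deformation equivalent to $\Omega$ form an open cone in $H^2(X,\mathbb{R})$, which we call the \textit{symplectic cone}. It is a basic problem to compute it. For 4-manifolds with $b^+=1$ the answer is known through work of McDuff, Biran, and Li and Liu (see \cite{McDuff}, \cite{Biran} and \cite{LiLiu}). The proofs use inflation along curves provided by Seiberg-Witten theory, and this tool is not available in higher dimensions. If $X$ is a fibre bundle, the problem contains the question how large the fibres can be made relative to the base. Polterovich studied this question in \cite{Polterovich} and related it to the curvature of connections.\\

\noindent \textbf{1.2.} We consider the problem for the oriented $S^2$-bundles $X_p$ over the complex projective plane $\PP^2$. They are classified by their Pontryagin number $p$, which is congruent to 0 or 1 modulo 4, and they are all rational projective threefolds. Let $h$ be the pull-back of the hyperplane class and let $\xi$ be half the Euler class of the vertical tangent bundle. Then $c_1(X_p)=2\xi+3h$. For $p\geq 0$ the Hodge-Riemann relations force a K\"ahler class $s\xi+th$ to satisfy
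\[ t>\tfrac{1}{2}\sqrt{p}\,s, \]
so for large $p$ the fibres of a K\"ahler form are small. A familiar way to leave the K\"ahler cone is to add the real part of a holomorphic 2-form (see \cite{Draghici}). In a related direction, Cho used a sphere bundle over a K3 surface to deform a K\"ahler form into one without the Hard Lefschetz property \cite{Cho}. But $X_p$ carries no holomorphic 2-forms.\\

\noindent \textbf{1.3.} The closest earlier work concerns $p=5$. Tolman constructed symplectic forms on a 6-manifold that are invariant under a 2-torus and admit no invariant K\"ahler structure \cite{Tolman}. Goertsches, Konstantis and Zoller identified her manifold with $X_5$ \cite{GKZ}. Lindsay and Panov then proved that some of these forms admit no compatible K\"ahler structure at all \cite{LindsayPanov}. Hence one should not expect K\"ahler geometry alone to give the symplectic cone of $X_p$.\\

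\noindent \textbf{1.4.} We compute this cone for all $p\geq 0$. Precise definitions are given in Section 2.\\

\noindent \textbf{Main theorem.} \textsl{Let $p\geq 0$. The class $s\xi+th$ lies in the symplectic cone of $X_p$ if and only if $s>0$ and
\begin{itemize}
\item $t>\frac{1}{2}\sqrt{p}\,s$, in case $p\in\{0,1,4\}$,
\item $t>\frac{3}{2}\,s$, in case $p\geq 5$.
\end{itemize}}

\noindent The proof occupies Section 3. The symplectic forms come from the holomorphic 2-form on a K3 double cover of $\PP^2$. The obstruction is a Gromov-Witten invariant in a class on which $c_1$ vanishes. In Section 4 we compare the result with the K\"ahler cones and with weak Fano threefolds, and we show that it does not extend to negative $p$. We make no claim about symplectic forms in other deformation classes.

\section{Coupling forms and Gromov-Witten invariants}
\noindent \textbf{2.1.} Since $H^3(\PP^2,\mathbb{Z})=0$, every oriented $S^2$-bundle over $\PP^2$ is the bundle $\pi:P(E)\to\PP^2$ of lines in a smooth complex vector bundle $E$ of rank 2. Its Pontryagin number is
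\[ p=c_1(E)^2-4c_2(E). \]
After tensoring with a line bundle we have $c_1(E)\in\{0,1\}$, and $E$ is determined by its Chern classes. So $p$ determines $P(E)$, which we denote by $X_p$. Every such $E$ admits a holomorphic structure \cite{Schwarzenberger}. We put $\delta:=p/4$. The ring $H^{\bullet}(X_p,\mathbb{R})$ is generated by $h$ and $\xi$, with
\[ h^3=0,\qquad \xi^2=\delta h^2,\qquad \xi h^2=\pt. \]

\noindent \textbf{2.2.} Choose a Hermitian metric and a unitary connection on $E$. Let $R$ be $\frac{i}{2\pi}$ times the curvature and let $R_0$ be its trace-free part. This is a 2-form with values in Hermitian endomorphisms, and
\[ p=2\int_{\PP^2}\tr(R_0\wedge R_0). \tag{1} \]
The connection splits the tangent bundle of $X_p$ into a vertical and a horizontal part. Both are complex vector bundles, so we get an almost complex structure $J$ for which $\pi$ is holomorphic.

The connection also defines the \textit{coupling form} $\Xi$ (see \cite{GLS}). It is the Chern form of the dual of the tautological line bundle plus $\frac12\pi^*\tr R$, so it is closed and represents $\xi$. The vertical and horizontal spaces are orthogonal for $\Xi$. On the vertical space $\Xi$ is the Fubini-Study form. On the horizontal space at the line spanned by a unit vector $x$ it is $-\langle R_0x,x\rangle$. Therefore, if $\beta$ is a closed 2-form on $\PP^2$ with
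\[ \beta(v,iv)>\|R_0(v,iv)\| \quad\text{for all tangent vectors } v\neq 0, \tag{2} \]
then $\Xi+\pi^*\beta$ tames $J$ and is symplectic. Here $\|\cdot\|$ is the operator norm. Any two forms obtained in this way are deformation equivalent: add a large K\"ahler form to $\beta$ and then interpolate the metrics and connections.\\

\noindent \textbf{2.3. Definition.} The \textit{symplectic cone} of $X_p$ is the set of classes of the symplectic forms that can be joined to the forms of 2.2 by a path of symplectic forms.\\

\noindent \textbf{2.4. Remark.}
\begin{enumerate}
\item If $E$ is holomorphic and we use a Chern connection, then $J$ is the complex structure of $P(E)$. The forms taming $J$ form a convex set. So the deformation class in Definition 2.3 contains the K\"ahler forms for all holomorphic structures on $E$.
\item Condition (2) involves only the $(1,1)$-part of $R_0$, whereas the parts of type $(2,0)$ and $(0,2)$ contribute positively to (1). This is why a bound independent of $p$ is possible.
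\end{enumerate}

\noindent \textbf{2.5.} We use the genus zero Gromov-Witten invariants $\langle x_1,\ldots,x_n\rangle_A$ of $X_p$ for nonzero classes $A\in H_2(X_p,\mathbb{Z})$. Every symplectic 6-manifold is semipositive, so \cite[Chapters 7 and 11]{McDuffSalamon} applies. For $n<3$ the invariants are defined by the divisor rule below. We need the following facts.
\begin{enumerate}
\item The invariants depend only on the deformation class. If $\langle x_1,\ldots,x_n\rangle_A\neq 0$, then for every tamed almost complex structure there is a genus zero stable map in the class $A$ that meets given cycles dual to the $x_i$. In particular, every class in the symplectic cone is then positive on $A$.
\item The invariant vanishes unless $\sum\deg x_i=2(c_1\cdot A+n)$, and it vanishes if some $x_i$ equals 1. For $\gamma\in H^2$ we have $\langle\gamma,x_1,\ldots,x_n\rangle_A=(\gamma\cdot A)\langle x_1,\ldots,x_n\rangle_A$.
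\item Define operators $\Gamma_A$ on cohomology by $\int(\Gamma_Ax)\,y=\langle x,y\rangle_A$. For $\gamma\in H^2$ the operators of quantum multiplication
\[ x\mapsto \gamma x+\sum_{A\neq 0}(\gamma\cdot A)\,q^A\,\Gamma_Ax \]
commute with each other.
\end{enumerate}

\noindent \textbf{2.6. Example.} Let $\omega$ be the Fubini-Study form on $\PP^2$ with lines of area 1. For $j\geq 0$ the bundle $\OO\oplus\OO(j)$ has $p=j^2$ and carries a connection with $R_0=\frac{j}{2}\diag(-\omega,\omega)$. So (2) holds for $\beta=t\omega$ with $t>j/2$.

\section{Proof of the main theorem}
\noindent \textbf{3.1.} The statement to be proved is the following.\\

\noindent \textbf{Theorem.} \textsl{Let $p\geq 0$. Put $t_p=\frac12\sqrt p$ for $p\leq 4$ and $t_p=\frac32$ for $p\geq 5$. Then the symplectic cone of $X_p$ is $\{s\xi+th \mid s>0,\ t>t_ps\}$.}\\

\noindent \textbf{Remark.} Rank 2 bundles on $\PP^2$ were obtained as direct images of line bundles on double planes by Schwarzenberger \cite{Schwarzenberger}. We apply this idea to a line bundle that is not holomorphic. The metric in 3.4 is of the decoupled type known from the theory of Higgs bundles (see \cite{MSWW}). The use of associativity in 3.6 follows Kontsevich and Manin \cite{KontsevichManin}.\\

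\noindent We construct the symplectic forms in 3.2--3.4 and compute the obstruction in 3.5 and 3.6.\\

\noindent \textbf{3.2.} Write $p=e+4m$ with $e\in\{0,1\}$ and assume $m\geq 1$. Put $n_1=3-e$ and $n_2=3+e$. Call a pair $(f_1,f_2)$ of ternary forms of degrees $n_1,n_2$ \textit{admissible} if the curves $C_j=\{f_j=0\}$ are smooth and meet transversally. They then meet in $r=9-e$ points. Put $C=C_1\cup C_2$.

The double plane $y^2=f_1f_2$ has $r$ nodes, and its minimal resolution $\Sigma$ is a K3 surface. Let $\rho:\Sigma\to\PP^2$ be the projection, $\iota$ the covering involution and $D=\rho^{-1}(C)$. A neighbourhood of $D$ is covered by charts with coordinates $z,w$ in which
\[ \rho(z,w)=(z^2,w),\ \ y=z, \qquad\text{or}\qquad \rho(z,w)=(z^2w,w),\ \ y=zw. \tag{3} \]
Here $C$ is given by the first coordinate in the first case and by the product of the coordinates in the second. So $D=\{y=0\}$ has normal crossings. A holomorphic 2-form $\sigma$ on $\Sigma$ satisfies $\iota^*\sigma=-\sigma$.\\

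\noindent \textbf{Lemma.} \textsl{There are an admissible pair and a holomorphic 2-form $\sigma$ on $\Sigma$ such that the class of $\Rea\sigma$ is integral and has square $2m$.}\\

\noindent \textit{Proof.} Let $H$ be the pull-back of the hyperplane class and let $Z_1,\ldots,Z_r$ be the exceptional curves. They span a sublattice of $H^2(\Sigma,\mathbb{Z})$ of discriminant $\pm2^{r+1}$. Its orthogonal complement $\Lambda$ is even, of signature $(2,10+e)$, and does not depend on the pair. By (3) the class $n_1H-\sum Z_i$ is divisible by 2. Since $H^2(\Sigma,\mathbb{Z})$ is unimodular, the order of the discriminant group of $\Lambda$ thus divides $2^{r-1}$, and this group has at most 8 generators.

An even indefinite lattice splits off a hyperbolic plane if its rank exceeds the number of generators of its discriminant group by at least 3 (\cite[Corollary 1.13.5]{Nikulin}). This applies to $\Lambda$. So there is a $\lambda\in\Lambda$ with $\lambda^2=2m$.

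The period domain
\[ \mathcal{P}=\{[x]\in\PP(\Lambda\otimes\mathbb{C})\mid x^2=0,\ x\cdot\bar x>0\} \]
has dimension $10+e$. Its two components are exchanged by the isometry that is $-1$ on the hyperbolic plane and $1$ on its complement. Hence $O(\Lambda)\backslash\mathcal{P}$ is an irreducible quasi-projective variety. The period map from the variety of admissible pairs to it is algebraic by \cite{Borel}.

By the Torelli theorem (see \cite[Chapter 7]{Huybrechts}), only countably many K3 surfaces occur in a fibre of the period map. Each has countably many classes $H$, and $(\Sigma,H)$ determines $C$ up to projective equivalence. So the fibres have dimension at most $8+2$, where the 2 accounts for scaling $f_1$ and $f_2$. The admissible pairs form a variety of dimension $20+e$, so the period map is dominant. Thus all points of $\mathcal{P}$ outside a nowhere dense analytic subset are periods of admissible pairs.

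Consider the points $[\lambda+i\mu]$ with $\mu\in\Lambda\otimes\mathbb{R}$, $\mu\cdot\lambda=0$ and $\mu^2=2m$. Such points exist because $\Lambda$ has two positive directions, and they lie in $\mathcal{P}$. Allowing complex $\mu$ gives an affine chart of the quadric $x^2=0$. So these points form a totally real submanifold of maximal dimension, which cannot lie in a nowhere dense analytic subset. One of them is therefore a period, and we scale $\sigma$ to have class $\lambda+i\mu$. \hfill $\blacksquare$\\

\noindent \textbf{3.3.} Fix $f_1,f_2$ and $\sigma$ as in Lemma 3.2. We write $|\cdot|$ for the Fubini-Study norms on the bundles $\OO(n)$, and we scale the $f_j$ so that $|f_j|\leq 1$. Put $u_j=\log|f_j|^2$. Outside $C_j$ we have $\frac{i}{2\pi}\partial\bar\partial u_j=-n_j\omega$.

Let $\chi$ be a smooth convex function on $\mathbb{R}$ that is constant near $-\infty$ and has $0\leq\chi'\leq 1$. Then
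\[ \tau_j(\chi):=n_j\omega+\tfrac{i}{2\pi}\partial\bar\partial\chi(u_j)=\bigl(1-\chi'(u_j)\bigr)n_j\omega+\chi''(u_j)\,\tfrac{i}{2\pi}\partial u_j\wedge\bar\partial u_j \tag{4} \]
is a smooth closed semipositive form on $\PP^2$ in the class $n_jh$.\\

\noindent \textbf{Lemma.} \textsl{For every $\varepsilon>0$ there are a closed real 2-form $\eta$ on $\Sigma$ and a K\"ahler form $\kappa$ on $\PP^2$ in the class $7h$ such that
\begin{enumerate}
\item $\eta$ is cohomologous to $\Rea\sigma$, vanishes near $D$ and satisfies $\iota^*\eta=-\eta$,
\item $|\eta(v,iv)|\leq\varepsilon\,\rho^*\kappa(v,iv)$ for all tangent vectors $v$ of $\Sigma$.
\end{enumerate}}

\noindent \textit{Proof.} We first find a primitive $\alpha$ of $\Rea\sigma$ near $D$ whose pull-back to every component of $D$ is zero. Take a neighbourhood that deformation retracts onto $D$. Its second homology is spanned by the components of $D$, and $\sigma$ pulls back to zero on these curves. So $\Rea\sigma$ has a primitive $\alpha$ there.

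The pull-backs of $\alpha$ to the components are closed, so integration of $\alpha$ defines a homomorphism $H_1(D)\to\mathbb{R}$. After subtracting a closed 1-form, this homomorphism is zero. The pull-backs are then the differentials of a continuous function on $D$ that is smooth on each component. As $D$ has normal crossings, this function extends smoothly, and we subtract the differential of an extension. Finally we replace $\alpha$ by $\frac12(\alpha-\iota^*\alpha)$.

On $\PP^2\setminus C$ consider the Hermitian metric
\[ \omega_{\log}=\omega+\tfrac{i}{2\pi}\bigl(\partial u_1\wedge\bar\partial u_1+\partial u_2\wedge\bar\partial u_2\bigr). \]
In the two kinds of charts (3) its pull-back is comparable to $|dz/z|^2+|dw|^2$ and to $|dz/z|^2+|dw/w|^2$ respectively. Write $\alpha=\Rea(a\,dz+b\,dw)$. By our choice of $\alpha$ we have $b=O(|z|)$, and in the second case also $a=O(|w|)$. So in both cases the norm of $\alpha$ with respect to $\rho^*\omega_{\log}$ is $O(|y|)$. Note that $|y|=\exp(u/4)$, where $u=u_1+u_2$.

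Fix a smooth function $\phi_0$ that equals 1 on $(-\infty,0]$ and 0 on $[1,\infty)$. For large $T$ put $\phi=\phi_0(u\circ\rho+T)$ and
\[ \eta=\Rea\sigma-d(\phi\alpha)=(1-\phi)\Rea\sigma-d\phi\wedge\alpha. \]
This form has the first property, and it is supported over $\{u\geq-T\}$. We have $\sigma(v,iv)=0$. The norm of $d\phi$ with respect to $\rho^*\omega_{\log}$ is bounded independently of $T$, and $u\leq 1-T$ on its support. Hence
\[ |\eta(v,iv)|\leq K\exp(-T/4)\,\rho^*\omega_{\log}(v,iv) \]
with a constant $K$ that does not depend on $T$.

Choose a function $\psi$ of the kind allowed in (4) with $\psi''\geq\frac{1}{2T}$ on $[-T,0]$. Put $\kappa=\omega+\tau_1(\psi)+\tau_2(\psi)$. On $\{u\geq -T\}$ both $u_j$ lie in $[-T,0]$, so there $\omega_{\log}\leq 2T\kappa$. It remains to take $T$ so large that $2KT\exp(-T/4)\leq\varepsilon$. \hfill $\blacksquare$\\

\noindent \textbf{3.4. Proposition.} \textsl{If $p\geq 4$ and $t>\frac32$, then $\xi+th$ lies in the symplectic cone of $X_p$.}\\

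\noindent \textit{Proof.} Write $t=\frac32+14\varepsilon$ and take $\eta$ and $\kappa$ from Lemma 3.3. The class of $\eta$ is integral. So $\eta$ is the Chern form of a unitary connection on a Hermitian line bundle $L$ over $\Sigma$, and $L$ is flat near $D$.

The fibres of $D\to C$ are points or projective lines, so this map induces an isomorphism on $H^1(-,U(1))$. Moreover $C$ and $D$ are deformation retracts of arbitrarily small neighbourhoods, and $\rho$ is proper. It follows that there are an open neighbourhood $W$ of $C$ and a flat unitary line bundle $L'$ on $W$ such that
\[ L\cong\rho^*L' \quad\text{over }\rho^{-1}(W), \tag{5} \]
compatibly with metrics and connections.

Choose $T'$ so large that $W$ and $V=\{u_1>-T',\,u_2>-T'\}$ cover $\PP^2$. Take $\chi$ as in (4) with $\chi(x)=x$ for $x\geq -T'$, and put $\tau_j=\tau_j(\chi)$. These two forms vanish on $V$. We give $E_0=\OO\oplus\OO(e)$ the smooth metric
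\[ \|(a,b)\|^2=\exp\bigl(\tfrac12\chi(u_2)\bigr)|a|^2+\exp\bigl(\tfrac12\chi(u_1)\bigr)|b|^2. \]
By (4) its Chern connection has
\[ R=\tfrac{3+e}{2}\,\omega\cdot\mathrm{id}-\tfrac12\diag(\tau_2,\tau_1),\qquad R_0=\tfrac14\diag(\tau_1-\tau_2,\tau_2-\tau_1). \tag{6} \]

Over $V$ the metric is $|f_2||a|^2+|f_1||b|^2$. The two lines spanned by $(1,y/f_1)$ and $(1,-y/f_1)$ are therefore orthogonal. They vary holomorphically, so they are parallel. Together they form a Hermitian line bundle $M$ with connection on the unramified double cover $\rho^{-1}(V)$, and $E_0|_V=\rho_*M$. By (6) the Chern form of $M$ is $\frac{3+e}{2}\rho^*\omega$.

Now define a Hermitian bundle $E$ with unitary connection by
\[ E|_W=E_0\otimes L',\qquad E|_V=\rho_*(M\otimes L). \]
The two pieces are identified over $V\cap W$ by (5). Over $W$ the form $R_0$ of $E$ is given by (6). Over $V$ we use $\iota^*\eta=-\eta$ and find $R_0=\diag(\eta,-\eta)$, where $\eta$ is read on one local sheet. Both expressions vanish on $V\cap W$. By (1) the Pontryagin number of $P(E)$ is
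\[ e^2+2\int_\Sigma\eta\wedge\eta=e+4m=p. \]
So $P(E)=X_p$. At every point of $\PP^2$ we have
\[ \|R_0(v,iv)\|\leq\bigl(\tfrac14(\tau_1+\tau_2)+\varepsilon\kappa\bigr)(v,iv). \]
Thus (2) holds for $\beta=\frac14(\tau_1+\tau_2)+2\varepsilon\kappa$, whose class is $(\frac64+14\varepsilon)h=th$. \hfill $\blacksquare$\\

\noindent \textbf{3.5.} We turn to the obstruction. Here and in 3.6 the number $p$ is arbitrary. We denote a class $A$ by the pair $(d,k)=(h\cdot A,\xi\cdot A)$, so that $c_1\cdot A=3d+2k$. The fibre has class $(0,1)$. A section over a line $\ell$ has class $(1,k)$, where $2k$ is its self-intersection in $\pi^{-1}(\ell)$. In particular $2k\equiv dp \pmod 2$ for all classes.\\

\noindent \textbf{Lemma.}
\textsl{\begin{enumerate}
\item We have $\Gamma_{0,1}=\pi^*\pi_*$, and $\Gamma_{d,k}=0$ for all other classes with $d\leq 0$.
\item For even $p$ we have $\langle\pt,h^2\rangle_{1,0}=1$. For odd $p$ we have $\langle\pt,\pt\rangle_{1,1/2}=1$.
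\end{enumerate}}

\noindent \textit{Proof.} Normalize $c_1(E)=e\in\{0,1\}$ and fix a line $\ell$. Choose a connection that induces the holomorphic structure $\OO\oplus\OO(e)$ over $\ell$, and let $J$ be as in 2.2.

Since $\pi$ is holomorphic, a stable map has $d\geq 0$, and it lies in a fibre if $d=0$. The fibres are regular curves parametrized by $\PP^2$, which gives $\Gamma_{0,1}$. In the class $(0,2)$ the only two-point invariant allowed by degree is $\langle\pt,\pt\rangle$. It vanishes, since the two points can be put in different fibres. For $k\geq 3$ the degree allows none.

A stable map with $d=1$ that meets two distinct fibres over $\ell$ lies in $\pi^{-1}(\ell)$. For $e=0$ this surface is $\PP^1\times\PP^1$, and we count the constant section through a given point. For $e=1$ it is the blow-up of a plane in a point, and we count the line through two general points. In both cases there is exactly one stable map, and it is embedded.

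The linearized Cauchy-Riemann operator on its normal bundle is triangular. The diagonal terms act on line bundles of degrees $e$ and 1, and the constraints impose $e+1$ and 2 zeros respectively. So we are left with Cauchy-Riemann operators on line bundles of degree $-1$, and these are always invertible. This persists along the linear homotopy to the complex linear part. Hence the curve is cut out transversally and counts with sign $+1$. \hfill $\blacksquare$\\

\noindent \textbf{3.6. Proposition.} \textsl{For odd $p$ we have
\[ \langle h^2,h^2\rangle_{1,-1/2}=1,\qquad \langle\ \rangle_{1,-3/2}=\frac{(p-1)(p+3)}{32}. \]
For even $p=4\delta$ we have
\[ \langle h^2\rangle_{1,-1}=-\delta,\qquad \langle\ \rangle_{2,-3}=-\frac{(\delta-1)\delta(\delta+1)(\delta+2)(\delta+3)}{120}. \]}

\noindent \textit{Proof.} Let $A=(d,k)$ and put $\gamma=kh-d\xi$. Take the coefficient of $q^A$ in the commutator of the quantum multiplications by $h$ and $\xi$. This gives
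\[ \langle\gamma x,y\rangle_A-\langle x,\gamma y\rangle_A=\sum(d_1k_2-k_1d_2)\int(\Gamma_{d_2,k_2}x)(\Gamma_{d_1,k_1}y), \]
where the sum is over all decompositions $A=(d_1,k_1)+(d_2,k_2)$ into nonzero classes. Write $x'=\pi^*\pi_*x$. Thus $\xi'=1$, $(\xi h)'=h$, $\pt'=h^2$ and $h'=(h^2)'=0$. By Lemma 3.5 we obtain for $d\geq 1$
\[ \langle\gamma x,y\rangle_{d,k}-\langle x,\gamma y\rangle_{d,k}=d\,\langle x',y\rangle_{d,k-1}-d\,\langle x,y'\rangle_{d,k-1}+Q, \tag{7} \]
where $Q$ collects the terms with $d_1,d_2>0$. For $d=1$ we have $Q=0$.\\

\noindent Let first $p$ be odd. In the class $(1,-\frac12)$ put
\[ a=\langle\pt\rangle,\quad g=\langle h^2,h^2\rangle,\quad b=\langle\xi h,h^2\rangle,\quad c=\langle\xi h,\xi h\rangle, \tag{8} \]
and put $N=\langle\ \rangle_{1,-3/2}$. Then (7) gives the following equations.
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|l}
(d,k) & (x,y) & \text{equation}\\ \hline
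(1,\frac12) & (h^2,\pt) & -1=-g\\
(1,\frac12) & (\xi h,\pt) & \frac12=a-b\\
(1,-\frac12) & (h^2,\xi) & \frac12a+\frac12b+\delta g=0\\
(1,-\frac12) & (\xi h,h) & -\frac12a+\frac12b+c=N\\
(1,-\frac12) & (\xi h,\xi) & \frac14a+\frac12c+\delta b=-\frac32N
\end{array} \]
The first four yield $g=1$, $a=\frac14-\delta$, $b=-\frac14-\delta$ and $c=N+\frac14$. The last one then becomes $2N=(\delta-\frac14)(\delta+\frac34)$, as claimed.\\

\noindent Now let $p$ be even. Put $a_1=\langle h^2\rangle_{1,-1}$, $a_2=\langle\xi h\rangle_{1,-1}$ and $a_3=\langle\xi h,\pt\rangle_{1,0}$. For $d=1$ we get
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|l}
(d,k) & (x,y) & \text{equation}\\ \hline
(1,0) & (\pt,h) & a_3=a_1\\
(1,0) & (\pt,\xi) & \delta=-a_1\\
(1,-1) & (h,\xi) & (1+\delta)a_1+2a_2=0
\end{array} \]
So $a_1=a_3=-\delta$ and $a_2=\frac12\delta(\delta+1)$.

By 2.5 (2) the operator $\Gamma_{1,k}$ vanishes unless $k\in\{-1,0\}$. Hence $Q=0$ for the class $(2,-2)$. We also have $\Gamma_{1,-1}\pt=0$ and $\Gamma_{1,0}\pt=\xi-\delta h$. So for the class $(2,-1)$, with $x\in H^4$ and $y=\pt$,
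\[ Q=-\langle x,\xi-\delta h\rangle_{1,-1}=(1+\delta)\langle x\rangle_{1,-1}. \]
Define $a,g,b,c$ by (8), this time in the class $(2,-2)$. Put $w=\langle\pt,\pt\rangle_{2,-1}$ and $N=\langle\ \rangle_{2,-3}$. Then (7) gives
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|l}
(d,k) & (x,y) & \text{equation}\\ \hline
(2,-1) & (h^2,\pt) & -2w=-2g+(1+\delta)a_1\\
(2,-1) & (\xi h,\pt) & -w=4a-2b+(1+\delta)a_2\\
(2,-2) & (h^2,h) & -4a+2g+2b=0\\
(2,-2) & (h^2,\xi) & 4a+2b+2\delta g=0\\
(2,-2) & (\xi h,h) & -4a+2b+2c=8N\\
(2,-2) & (\xi h,\xi) & 4a+2c+2\delta b=-12N
\end{array} \]
The third and fourth equations yield $a=\frac14(1-\delta)g$ and $b=-\frac12(1+\delta)g$. Eliminating $w$ from the first two gives
\[ 6g=(1+\delta)(a_1-2a_2)=-\delta(\delta+1)(\delta+2). \]
The difference of the last two is
\[ 20N=-8a+2(1-\delta)b=(\delta-1)(\delta+3)g, \]
and the formula follows. \hfill $\blacksquare$\\

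\noindent \textbf{3.7.} \textit{Proof of the theorem.} The classes with $s>0$ and $t>t_ps$ lie in the symplectic cone. After rescaling, this is Example 2.6 for $p\leq 4$ and Proposition 3.4 for $p\geq 5$.

Conversely, let $s\xi+th$ lie in the cone. By 2.5 (1) we have $sk+td>0$ for every class $(d,k)$ that carries a nonzero invariant. The fibre class gives $s>0$. For $p=0,1,4$ we use the classes $(1,0)$, $(1,-\frac12)$ and $(1,-1)$ respectively. They carry nonzero invariants by Lemma 3.5 and Proposition 3.6, and they give $t>\frac12\sqrt p\,s$. For odd $p\geq 5$ the invariant in the class $(1,-\frac32)$ is nonzero. For even $p\geq 5$ we have $\delta\geq 2$, so the invariant in the class $(2,-3)$ is nonzero. In both cases $t>\frac32s$. \hfill $\blacksquare$

\section{Examples}
\noindent \textbf{4.1. Example.} We begin with the position of the K\"ahler classes. In the basis $h,\xi$ of $H^2$ the Lefschetz form $\int xy\,(\xi+th)$ has the matrix
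\[ \begin{pmatrix}1&t\\ t&p/4\end{pmatrix}. \]
For a K\"ahler class it must have signature $(1,1)$. So if $p>9$, the symplectic classes with $\frac32<t\leq\frac12\sqrt p$ are not K\"ahler for any complex structure on $X_p$. The wall on which the Lefschetz form degenerates lies in the interior of the symplectic cone.

For the toric threefold $P(\OO\oplus\OO(j))$ the K\"ahler cone is given by $t>js/2>0$. It equals the symplectic cone exactly when $j\leq 3$. For $j=3$ the class $(1,-\frac32)$ is that of a line in a plane with normal bundle $\OO(-3)$, and Proposition 3.6 returns the well-known invariant 3.\\

\noindent \textbf{4.2. Example.} Consider Tolman's manifold $X_5$ (compare \cite{LindsayPanov}). A holomorphic bundle $E$ with $c_1=c_2=-1$ is unstable, by the Bogomolov inequality. So for some $n\geq 0$ the bundle $E(-n)$ has a section with isolated zeros. Their number is $n^2+n-1$. Hence $n\geq 1$ and there is at least one zero.

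On a line through a zero, $E$ has a subbundle of degree at least 2. This gives a holomorphic curve of class $(1,k)$ with $k\leq-\frac52$. So all K\"ahler classes on $P(E)$ have $t>\frac52s$, whereas the symplectic cone extends to $t>\frac32s$. Its boundary is detected by the invariant $\langle\ \rangle_{1,-3/2}=1$.\\

\noindent \textbf{4.3. Example.} For $p\geq 5$ the class $c_1=2\xi+3h$ spans a boundary ray of the symplectic cone, and
\[ c_1^3=54+2p. \]
Thus $X_p$ is a symplectic analogue of a weak Fano threefold, i.e.\ of a smooth projective threefold with nef and big anticanonical class. For these Prokhorov's bound for the anticanonical model gives $c_1^3\leq 72$ (see \cite{Prokhorov}), and equality holds for $p=9$. The main theorem shows that there is no such bound in the symplectic category.

Fine and Panov ask whether there are non-algebraic symplectic Fano manifolds of dimension 6, where now $c_1$ itself is required to be the symplectic class (see \cite{FinePanov}). Our examples do not answer this question. For $p\geq 5$ the class $c_1$ is a limit of symplectic classes, but by Proposition 3.6 it is never reached within the deformation class.\\

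\noindent \textbf{4.4. Example.} Finally we show that the condition $p\geq 0$ cannot be dropped. Let $f:\PP^2\to\PP^2$ be a morphism given by forms of degree $j\geq 1$, and let $E$ be the pull-back of the tangent bundle. Then $p=-3j^2$. The pull-back of the Fubini-Study connection has $\|R_0(v,iv)\|=\frac12f^*\omega(v,iv)$. So by (2) the symplectic cone contains all classes with $t>js/2>0$.

It contains no others, because it is connected, $s$ is positive on it, and the volume
\[ (s\xi+th)^3=3s\bigl(t^2-\tfrac14j^2s^2\bigr) \]
cannot vanish on it. Hence along this sequence the symplectic cones do shrink to a ray. We have not determined the cone for general negative $p$.

\end{document}
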